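\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[boxed]{algorithm}
\usepackage{algorithmic}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cost}{\mathrm{cost}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Price}{\textsc{Price}}

\title{Sample-Optimal Constant-Factor Approximation\\ of Min-Sum $k$-Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Min-sum $k$-clustering asks for a partition of $n$ points of a metric space into $k$ clusters that minimizes the sum of all distances within clusters. When $k$ is part of the input, the best ratio known in polynomial time was $O(\log n)$, due to Behsaz, Friggstad, Salavatipour and Sivakumar. Constant ratios were known for small $k$, or for algorithms allowed to open extra clusters or to discard points.

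We give a deterministic polynomial-time constant-factor approximation for every $k$, with no extra clusters and no discarded points. A randomized version reads only $O(nk)$ entries of the distance matrix, which is optimal. The same guarantees hold for squared distances. Our main tool is the random-pivot overestimate that Indyk, Vakilian, Wagner and Woodruff used for low-rank approximation of distance matrices.
\end{abstract}

\section{Introduction}

A natural way to judge a clustering is to add up the distances between all pairs of points that it puts together. This objective goes back to Sahni and Gonzalez~\cite{SG76}. It does not refer to centers, and it discourages large clusters, because the number of pairs grows quadratically with the size. Formally:

\begin{definition}[min-sum $k$-clustering]
Let $(V,d)$ be a metric space on $n$ points. The cost of a set $S\subseteq V$ is $\cost(S)=\sum_{\{x,y\}\subseteq S}d(x,y)$. A \emph{clustering} $\cP$ is a partition of $V$ into nonempty sets, and $\cost(\cP)=\sum_{P\in\cP}\cost(P)$. Given $k$, the goal is to find a clustering with $|\cP|\le k$ of minimum cost. This minimum is denoted by $\OPT$.
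\end{definition}

The problem is well understood for small $k$. Guttmann-Beck and Hassin~\cite{GH98} gave a $2$-approximation in time $n^{O(k)}$. Approximation schemes were found by Indyk~\cite{Ind99} for $k=2$, and by Fernandez de la Vega, Karpinski, Kenyon and Rabani~\cite{FKKR03} for every fixed $k$. Czumaj and Sohler~\cite{CS10} obtained a $(4+\epsilon)$-approximation in sublinear time for $k=o(\log n/\log\log n)$. Very recently, Karthik, Lee, Rabani, Schwiegelshohn and Zhou~\cite{KLRSZ26} gave a fixed-parameter approximation scheme that runs in sublinear time.

For general $k$, the problem is NP-hard to approximate within a factor of $1.415$~\cite{CKL21}. Bartal, Charikar and Raz~\cite{BCR01} gave an $O(\epsilon^{-1}\log^{1+\epsilon}n)$-approximation in time $n^{O(1/\epsilon)}$, and a constant-factor approximation that uses $O(k)$ clusters. Behsaz, Friggstad, Salavatipour and Sivakumar~\cite{BFSS19} improved the ratio to $O(\log n)$, which to our knowledge is the best bound to date. Banerjee, Ostrovsky and Rabani~\cite{BOR21} reached a constant ratio with $k$ clusters by discarding a small constant fraction of the points. These works leave open whether the problem itself has a constant-factor approximation. We show that it does.

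\subsection{Our results}

\begin{theorem}[approximation]\label{thm:main}
There is a deterministic polynomial-time algorithm that, given $(V,d)$ and $k$, returns a clustering with at most $k$ clusters and cost at most $9400\cdot\OPT$.
\end{theorem}

The \emph{balanced $k$-median} problem of~\cite{BCR01,BFSS19} charges $|S|\sum_{x\in S}d(x,c)$ for a cluster $S$ with center $c$. For the best center this is within a factor of $2$ of $\cost(S)$ (Claim~\ref{clm:pivot}), so that problem has a constant-factor approximation as well.

A constant ratio can also be achieved without reading most of the input, and we determine how much of it has to be read.

\begin{theorem}[upper bound]\label{thm:ub}
There is a randomized polynomial-time algorithm that reads $O(nk)$ entries of the distance matrix and returns a clustering with at most $k$ clusters. With probability at least $0.99$, its cost is $O(\OPT)$.
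\end{theorem}

\begin{theorem}[lower bound]\label{thm:lb}
Let $2\le k\le n/2$ and $\gamma\ge1$. A randomized algorithm that returns a $\gamma$-approximation with probability at least $2/3$ on every input reads $\Omega(nk)$ entries in expectation on some input.
\end{theorem}

Appendix~\ref{app:relaxed} extends Theorems~\ref{thm:main} and~\ref{thm:ub} to squared distances, and in particular to $\ell_2^2$ min-sum clustering. The constants are large and we have not tried to reduce them. In Theorem~\ref{thm:ub} it is the number of entries read that is $O(nk)$. The running time is a larger polynomial.

\subsection{Our techniques}

Our starting point is an idea of Indyk, Vakilian, Wagner and Woodruff~\cite{IVWW19}. They estimate the row norms of a distance matrix by rerouting every distance through uniformly random pivots. By the triangle inequality the estimates err on one side only. An individual estimate may be far too large, but the expected \emph{sum} is within a constant factor of the truth, and their algorithm needs nothing more. For the cost of a single cluster, such a bound is the familiar link to balanced $k$-median~\cite{GH98}. We apply the idea to the cost of combining different clusters, and to the metric as a whole.

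\paragraph{Approximation.}
We follow the Lagrangian approach of Jain and Vazirani~\cite{JV01}. It replaces the bound $k$ by a price $\lambda$ per cluster, and then combines two solutions whose sizes lie on either side of $k$. Primal-dual algorithms for min-sum clustering appear in~\cite{BCR01,BOR21}. Both halves of the approach face the same obstacle: adding points to a cluster raises the cost of the points already in it.

For the first half we grow dual variables in the usual way, and then form clusters in reverse order of time. A cluster accepts additional points only until their dual values suffice to replace its original members. From then on, other clusters may take those members. This pays the price of each cluster in full and loses a constant factor only in the distances.

For the second half we show how to remove a single cluster. If $\cQ$ has $\Delta$ more clusters than $\cP$, we remove one at an added cost of $O((\cost(\cP)+\cost(\cQ))/\Delta)$. A bound of this type underlies the reverse greedy algorithm for $k$-median~\cite{CKY06}. Here the difficulty is that a cluster $Q\in\cQ$ may be scattered over many small clusters of $\cP$. We let all of these scattered points follow one random pivot. Sending $m$ points to a small cluster can be very expensive. However, each point is the pivot with probability $1/m$, which cancels the factor $m$, so the expected total stays bounded. Afterwards $Q$ has a single ``home'' in $\cP$, and its other points lie in clusters larger than $Q$. This structure yields $\Delta/2$ ways to remove a cluster, whose costs are charged to nearly disjoint parts of the two solutions.

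\paragraph{Upper bound.}
We attach each point to a random pivot, and replace each distance by the length of the route through the two pivots. The new metric dominates $d$ and is determined by $O(nk)$ entries. The error is one-sided, so it only has to be bounded in total on one optimal clustering. The pivots are chosen by the successive sampling of Mettu and Plaxton~\cite{MP04}. Adaptive sampling was previously applied to min-sum clustering in~\cite{CS10}.

\paragraph{Lower bound.}
This is the standard hidden-partition argument, used for $k$-median in~\cite{MP04}. We include it for completeness.

\section{Preliminaries}

Distances are nonnegative integers given in binary, and distinct points may be at distance zero. For $Y,Z\subseteq V$ let $D(Y,Z)=\sum_{y\in Y}\sum_{z\in Z}d(y,z)$, and write $D(x,Z)$ for $D(\{x\},Z)$. Thus $\cost(S)=\frac12D(S,S)$. The \emph{center} $c_S$ of a nonempty set $S$ is a point of $S$ that minimizes $D(\cdot,S)$. For a vector $\alpha$ indexed by $V$, let $\alpha(S)=\sum_{x\in S}\alpha_x$.

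\begin{claim}\label{clm:pivot}
For all nonempty $S,Y,Z\subseteq V$ and all $p,p'\in V$:
\begin{enumerate}
\item[(a)] $D(Y,Z)\le|Y||Z|\,d(p,p')+|Z|\,D(p,Y)+|Y|\,D(p',Z)$. In particular, $D(p,Z)\le|Z|\,d(p,p')+D(p',Z)$.
\item[(b)] $\cost(S)\le|S|\,D(p,S)$, and $|S|\,D(c_S,S)\le2\cost(S)$.
\item[(c)] $\cost(Y)\le\frac{|Y|}{|Z|}\,D(Y,Z)$.
\end{enumerate}
\end{claim}
\begin{proof}
For (a), sum $d(y,z)\le d(y,p)+d(p,p')+d(p',z)$ over $Y\times Z$. Taking $Y=Z=S$ and $p'=p$ gives the first part of (b). The second part holds because the average of $|S|D(p,S)$ over $p\in S$ is $2\cost(S)$. For (c), average the bound $\cost(Y)\le|Y|D(p,Y)$ over $p\in Z$.
\end{proof}

\section{Algorithm}

This section proves Theorem~\ref{thm:main}. Algorithm~\ref{alg:main} relies on two subroutines, whose guarantees are as follows.

\begin{theorem}[clustering at a price]\label{thm:price}
There is a deterministic polynomial-time algorithm $\Price(\lambda)$ that, given a rational $\lambda>0$, returns a clustering $\cQ$ such that every clustering $\cP$ satisfies
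\[ \cost(\cQ)\le94\,\bigl(2\cost(\cP)+\lambda(|\cP|-|\cQ|)\bigr). \]
\end{theorem}

\begin{theorem}[removing one cluster]\label{thm:remove}
There is a deterministic polynomial-time algorithm that, given clusterings $\cP,\cQ$ with $\Delta=|\cQ|-|\cP|\ge1$, returns a clustering $\cQ'$ with $|\cQ'|=|\cQ|-1$ and
\[ \cost(\cQ')\le\cost(\cQ)+\frac{22}{\Delta}\bigl(\cost(\cP)+\cost(\cQ)\bigr). \]
\end{theorem}

\begin{algorithm}[t]
\caption{Min-sum $k$-clustering}\label{alg:main}
\begin{algorithmic}[1]
\STATE Group together the points at distance zero. If there are at most $k$ groups, return them.
\STATE If $\Price(1/n)$ has at most $k$ clusters, return it.
\STATE By bisection, find $0<\lambda_1<\lambda_2\le\lambda_1+1/n$ such that $\cQ=\Price(\lambda_1)$ has $k+t$ clusters with $t\ge1$, and $\cP=\Price(\lambda_2)$ has $k-s$ clusters with $s\ge0$.
\STATE If $s\le22t$, return $\cP$.
\STATE Repeat $t$ times: replace $\cQ$ by the output of Theorem~\ref{thm:remove} on $\cP,\cQ$. Return $\cQ$.
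\end{algorithmic}
\end{algorithm}

\subsection{Clustering at a Price}

We first prove Theorem~\ref{thm:price}. Call $\alpha\in\mathbb R_{\ge0}^V$ \emph{feasible} if
\begin{equation}\label{eq:dual}
\alpha(S)\le\lambda+|S|\,D(c,S)\qquad\text{for all }S\subseteq V\text{ and }c\in V.
\end{equation}
Apply~\eqref{eq:dual} to each cluster of a clustering $\cP$ and its center. By Claim~\ref{clm:pivot}(b), a feasible $\alpha$ satisfies
\begin{equation}\label{eq:weak}
\alpha(V)\le\lambda|\cP|+2\cost(\cP).
\end{equation}

\paragraph{Growing the dual.}
Start with $\alpha=0$ and with all points \emph{active}. In round $i=1,2,\ldots$, raise the values of the active points at a common rate, until~\eqref{eq:dual} is tight for some pair $(S_i,c_i)$ such that $S_i$ contains an active point. Let $A_i$ be the set of active points of $S_i$, let $t_i$ be their common value, and let $m_i=|S_i|$. The points of $A_i$ now become inactive. The process ends, after $N\le n$ rounds, when no point is active.

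The final $\alpha$ is feasible, and every pair $(S_i,c_i)$ is tight for it. The sets $A_i$ partition $V$, and $0<t_1\le\cdots\le t_N$. Moreover $S_i\subseteq A_1\cup\cdots\cup A_i$, so $\alpha_y\le t_i$ for all $y\in S_i$.

Each round takes polynomial time. Fix the point $c$, the size $m$ of $S$, and the number $j\ge1$ of active points in $S$. The first such set to become tight consists of the $j$ active points nearest to $c$ and the $m-j$ inactive points with the largest $\alpha_y-m\,d(y,c)$. A round multiplies the common denominator of the values by at most $n$, so all numbers have polynomial length.

\begin{lemma}\label{lmm:tight}
For every $y\in S_i$, each of $m_i\,d(y,c_i)$, $D(c_i,S_i)$ and $D(y,S_i)$ is at most $\alpha_y$.
\end{lemma}
\begin{proof}
Let $S'=S_i\setminus\{y\}$. Subtracting~\eqref{eq:dual} for $(S',c_i)$ from the equality for $(S_i,c_i)$ gives
\[ \alpha_y\ge m_iD(c_i,S_i)-(m_i-1)D(c_i,S')=m_i\,d(y,c_i)+D(c_i,S'). \]
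The right-hand side bounds the first two quantities directly, and the third by the triangle inequality.
\end{proof}

\paragraph{Witnesses.}
Say that $j\le i$ is \emph{near} $i$ if $m_j\,d(x,c_j)\le3t_i$ for all $x\in A_i$. By Lemma~\ref{lmm:tight}, $i$ is near itself. The \emph{witness} $w(i)$ is an index $j$ near $i$ for which $m_j$ is smallest.

\begin{lemma}\label{lmm:witness}
If $\ell\le i$ and $S_\ell$ intersects $S_{w(i)}$, then $m_{w(i)}<2m_\ell$.
\end{lemma}
\begin{proof}
Let $j=w(i)$ and $y\in S_\ell\cap S_j$, so that $\alpha_y\le t_i$. Suppose that $m_\ell\le m_j/2$. By Lemma~\ref{lmm:tight}, every $x\in A_i$ satisfies
\[ m_\ell\,d(x,c_\ell)\le\tfrac12m_j\bigl(d(x,c_j)+d(c_j,y)\bigr)+m_\ell\,d(y,c_\ell)\le\tfrac12(3t_i+t_i)+t_i=3t_i. \]
So $\ell$ is near $i$, contradicting the choice of $j$.
\end{proof}

\paragraph{Forming the clusters.}
Each cluster $F$ is opened with a \emph{base} $B_F=S_j$ for some $j$, and we write $m_F=m_j$ and $o_F=c_j$. The set $B_F$ stays fixed, although its points may later be reassigned to other clusters. The cluster also collects a set $G_F$ of \emph{guests}, initially empty. It is \emph{hungry} in step $i$ if
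\[ \alpha(G_F)<2m_Ft_i. \]
Initially all points are unassigned. We perform steps $i=N,N-1,\ldots,1$, skipping step $i$ if all of $A_i$ is already assigned.
\begin{itemize}
\item If $S_{w(i)}$ intersects the base of a hungry cluster, let $F$ be such a cluster. Otherwise open a new cluster $F$ with base $S_{w(i)}$, and assign all of $S_{w(i)}$ to it, taking points from other clusters if necessary.
\item Assign to $F$, as guests, the points of $A_i$ that are still unassigned.
\end{itemize}
The output $\cQ$ is the final assignment. Guests from earlier steps lie in sets $A_{i'}$ with $i'>i$, which are disjoint from $S_{w(i)}$. Hence a guest is never reassigned. Also, a cluster that is not hungry never becomes hungry again, because $t_i$ does not increase from step to step.

\begin{lemma}\label{lmm:mass}
At the end, every cluster satisfies $\alpha(F)\ge\lambda+m_FD(o_F,B_F)+\frac12\alpha(G_F)$.
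\end{lemma}
\begin{proof}
By tightness, $\alpha(B_F)=\lambda+m_FD(o_F,B_F)$. So it suffices to show that the points $F$ loses have total value at most $\frac12\alpha(G_F)$. Suppose that $F$ first loses a point in step $i$. It is not hungry in that step, so $\alpha(G_F)\ge2m_Ft_i$. From then on it loses at most $m_F$ points, each of value at most $t_i$.
\end{proof}

In particular, no cluster is empty.

\begin{lemma}\label{lmm:guests}
At the end, every cluster satisfies $\cost(F)\le m_FD(o_F,B_F)+47\,\alpha(G_F)$.
\end{lemma}
\begin{proof}
Suppose that $F$ receives a set $A\subseteq A_i$ of guests in step $i$, and let $j=w(i)$. Whether or not $F$ is new, there is a point $y\in S_j\cap B_F$, and $\alpha_y\le t_i$. Also $m_F<2m_j$, by Lemma~\ref{lmm:witness} applied to the step $i'\ge i$ in which $F$ was opened. Lemma~\ref{lmm:tight} now gives $D(o_F,B_F)\le t_i$ and, for each $x\in A$,
\begin{equation}\label{eq:guest}
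m_F\,d(x,o_F)\le2m_j\bigl(d(x,c_j)+d(c_j,y)\bigr)+m_F\,d(y,o_F)\le9t_i=9\alpha_x.
\end{equation}

Let $G$ be the set of earlier guests of $F$. We have $\alpha(G)<2m_Ft_i$, since $F$ is hungry or new. Every point of $G$ has value at least $t_i$, so $|G|<2m_F$. Applying~\eqref{eq:guest} to these earlier guests gives $D(o_F,G)\le9\alpha(G)/m_F\le18t_i$. Therefore, for each $x\in A$,
\[ D(x,B_F\cup G)\le3m_F\,d(x,o_F)+D(o_F,B_F)+D(o_F,G)\le46t_i. \]
In addition, $D(x,A)\le D(x,S_i)\le t_i$ by Lemma~\ref{lmm:tight}. So adding $A$ raises $\cost(B_F\cup G)$ by at most $47|A|t_i=47\alpha(A)$.

Finally, $\cost(B_F)\le m_FD(o_F,B_F)$ by Claim~\ref{clm:pivot}(b), and $F\subseteq B_F\cup G_F$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:price}.}
Lemmas~\ref{lmm:mass} and~\ref{lmm:guests} give $\cost(F)\le94(\alpha(F)-\lambda)$. Sum over $F\in\cQ$ and apply~\eqref{eq:weak}. \qed

\subsection{Removing One Cluster}

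We now prove Theorem~\ref{thm:remove}. Let $P(x)\in\cP$ and $Q(x)\in\cQ$ be the clusters that contain $x$. Define
\[ b_x=|P(x)|\,d(x,c_{P(x)}),\qquad e_x=D(x,Q(x)). \]
Then $\sum_xe_x=2\cost(\cQ)$, and $\sum_xb_x\le2\cost(\cP)$ by Claim~\ref{clm:pivot}(b).

\paragraph{Random pivots.}
A point $x$ is \emph{low} if $|P(x)|\le|Q(x)|$, and \emph{high} otherwise. Let $L_Q$ be the set of low points of $Q\in\cQ$. For every $Q$ with $L_Q\ne\emptyset$, independently choose a uniformly random pivot $p_Q\in L_Q$. The cluster $P(p_Q)$ is the \emph{home} of $Q$. For $P\in\cP$, let $\widehat P$ consist of the high points of $P$ and the sets $L_Q$ of all $Q$ whose home is $P$. The sets $\widehat P$ are pairwise disjoint.

\begin{lemma}\label{lmm:pivots}
$\E\sum_{P\in\cP}\cost(\widehat P)\le\cost(\cP)+5\cost(\cQ)$.
\end{lemma}
\begin{proof}
Partition $V$ into \emph{blocks}: the nonempty sets $L_Q$, and a singleton for each high point. Regard a singleton as its own pivot. Two blocks lie in the same set $\widehat P$ exactly when their pivots lie in the same cluster of $\cP$. Pairs of points within a block contribute at most $\cost(\cQ)$ in total.

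For distinct blocks $B,B'$, each pair $(p,p')\in B\times B'$ is the pair of pivots with probability $1/(|B||B'|)$. By Claim~\ref{clm:pivot}(a), the expected contribution of the pairs of points between $B$ and $B'$ is at most
\[ \sum_{p\in B}\ \sum_{p'\in B'\cap P(p)}\left(d(p,p')+\frac{D(p,B)}{|B|}+\frac{D(p',B')}{|B'|}\right). \]
Summing over unordered pairs of blocks gives at most
\[ \cost(\cP)+\sum_B\sum_{p\in B}\frac{|P(p)|}{|B|}\,D(p,B). \]
A singleton adds nothing to the double sum. For $B=L_Q$ we have $|P(p)|\le|Q|$ for all $p\in B$. So by Claim~\ref{clm:pivot}(c), this block adds at most
\[ \frac{2|Q|}{|L_Q|}\cost(L_Q)\le2D(L_Q,Q)\le4\cost(Q).\qedhere \]
\end{proof}

The quantity $\sum_P\cost(\widehat P)$ is a sum over pairs of points, and each term depends on at most two pivots. Thus the method of conditional expectations finds, in polynomial time, pivots for which it is at most $\cost(\cP)+5\cost(\cQ)$. We fix such pivots.

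\paragraph{Hosts and roots.}
Call $Q\in\cQ$ a \emph{resident} of its home, and a \emph{visitor} of every $P\in\cP$ that contains a high point of $Q$. A visitor of $P$ has size less than $|P|$, and a resident has size at least $|P|$. Order $\cP$ by nonincreasing size. Then:
\begin{equation}\label{eq:order}
\text{if $Q$ has a home, it comes after every cluster that $Q$ visits.}
\end{equation}
Initially all clusters of $\cQ$ are \emph{available}. Scan $\cP$ in the above order, and do the following at each $P$.
\begin{enumerate}
\item Pair up the available residents of $P$ arbitrarily. Each pair is a \emph{root}. If one resident is left over, it is the \emph{inner host} of $P$.
\item If $P$ has no inner host but has available visitors, choose among them a cluster $Z$ that minimizes $D(c_P,Z)$. It is the \emph{outer host} of $P$.
\item Mark all these paired clusters and hosts as unavailable.
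\end{enumerate}
A cluster that is available after the scan has no home, and hence no low points. Each such cluster is a root by itself. There are at most $|\cP|$ hosts, and every other cluster of $\cQ$ belongs to a root, which has at most two clusters. Hence there are at least $\Delta/2$ roots.

\paragraph{Teams.}
Every root starts a \emph{team}, which initially consists of its one or two clusters. For a team $T$, let $X_{T,P}$ be the set of high points of $P$ that lie in clusters of $T$. Scan $\cP$ in the reverse order. If $P$ has an inner host, list the teams with $X_{T,P}\ne\emptyset$ by nonincreasing $|X_{T,P}|$, and add the inner host to the first team in the list, if the list is nonempty.

A cluster joins a team only at the start or when its home is scanned. So by~\eqref{eq:order}, the sets $X_{T,P}$ are already final when $P$ is scanned. The teams are disjoint, and they contain no outer hosts.

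Suppose that a member $Q$ of a team visits $P$. In the first scan, $Q$ stayed available until its home was reached, or until the end if it has no home. By~\eqref{eq:order}, it was an available visitor when $P$ was scanned. Consequently $P$ has a host, and if this is an outer host $Z$, then
\begin{equation}\label{eq:outer}
D(c_P,Z)\le D(c_P,Q).
\end{equation}

\paragraph{The clustering of a team.}
For each team $T$ we obtain a clustering $\cQ_T$ from $\cQ$, by moving all high points out of the clusters of $T$. A nonempty set $X=X_{T,P}$ is moved as follows.
\begin{enumerate}
\item[(A)] If $P$ has an outer host, move $X$ to that host.
\item[(B)] If $P$ has an inner host and $T$ is first in the list of $P$, move $X$ to that host. In this case the host belongs to $T$.
\item[(C)] Otherwise let $T'$ immediately precede $T$ in the list of $P$. Fix an injection $\psi:X_{T,P}\to X_{T',P}$, and move each $x\in X$ to the cluster $Q(\psi(x))$, which belongs to $T'$.
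\end{enumerate}
The root of $T$ receives no points. If it is a single cluster, it is now empty and we delete it. If it is a pair $Q,Q'$, we merge the remainders $L_Q$ and $L_{Q'}$. The other members of $T$ keep their nonempty sets of low points, and clusters outside $T$ lose nothing. Thus $|\cQ_T|=|\cQ|-1$.

\begin{lemma}\label{lmm:teams}
$\sum_T\bigl(\cost(\cQ_T)-\cost(\cQ)\bigr)\le9\cost(\cP)+11\cost(\cQ)$.
\end{lemma}
\begin{proof}
In $\cQ_T$, each host used in (A) or (B) receives points from a single $P$. The recipients under the three rules are distinct, being outer hosts, members of $T$, and members of other teams, respectively. Therefore $\cost(\cQ_T)-\cost(\cQ)$ is at most the sum of the following terms:
\begin{itemize}
\item $\cost(L_Q\cup L_{Q'})$, if the root is a pair $Q,Q'$;
\item $\cost(X)+D(X,Z)$, for each set $X$ moved to an outer host $Z$ by (A);
\item $\cost(L_H\cup X)$, for each set $X$ moved to an inner host $H$ by (B);
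\item $\cost(Y)+D(Y,Z)$, for each cluster $Z$ that receives points by (C), where $Y$ is the set of all points that it receives.
\end{itemize}

Take the sets $L_Q\cup L_{Q'}$, the sets $X$ from (A), and the sets $L_H\cup X$ from (B), over all teams. They are pairwise disjoint, and each is contained in some $\widehat P$. By the choice of pivots, their total cost is at most $\cost(\cP)+5\cost(\cQ)$.

Next, let $x\in P$ be moved to $Z$ by (A). Both $Z$ and $Q(x)$ visit $P$, so both are smaller than $P$. By~\eqref{eq:outer} and two uses of Claim~\ref{clm:pivot}(a),
\[ D(x,Z)\le|Z|\,d(x,c_P)+D(c_P,Q(x))\le\bigl(|Z|+|Q(x)|\bigr)\,d(x,c_P)+e_x\le2b_x+e_x. \]

Finally, let $Z$ receive the set $Y$ by (C). The map $\psi$ sends $Y$ into $Z$. It is injective on $Y$, because it is injective within each $P$ and satisfies $P(\psi(x))=P(x)$. Hence $|Y|\le|Z|$, and Claim~\ref{clm:pivot}(c) gives $\cost(Y)\le D(Y,Z)$. For $x\in Y$, the cluster $Z$ visits $P(x)$, so $|Z|<|P(x)|$ and
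\[ D(x,Z)\le|Z|\,d(x,\psi(x))+e_{\psi(x)}\le b_x+b_{\psi(x)}+e_{\psi(x)}. \]
The term for $Z$ is therefore at most $2\sum_{x\in Y}(b_x+b_{\psi(x)}+e_{\psi(x)})$.

A point is moved only by its own team, at a charge of at most $2b_x+e_x$. A point $y$ is an image under $\psi$ at most once, namely for the team that follows its own in the list of $P(y)$, at a charge of $2b_y+2e_y$. These charges add up to at most $4\sum_xb_x+3\sum_xe_x\le8\cost(\cP)+6\cost(\cQ)$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:remove}.}
Compute $\cQ_T$ for every team and return the cheapest one. There are at least $\Delta/2$ teams, so the bound follows from Lemma~\ref{lmm:teams}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

If Algorithm~\ref{alg:main} stops in Step 1, the cost is zero. Otherwise $\OPT\ge1$, since distances are integers. By Theorem~\ref{thm:price}, the output $\cQ_\lambda$ of $\Price(\lambda)$ satisfies
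\begin{equation}\label{eq:lmp}
0\le\cost(\cQ_\lambda)\le94\bigl(2\,\OPT+\lambda(k-|\cQ_\lambda|)\bigr).
\end{equation}
In particular, a clustering returned in Step 2 costs at most $282\cdot\OPT$.

For $\lambda=2\cost(V)+1$, applying Theorem~\ref{thm:price} with $\cP=\{V\}$ shows that $|\cQ_\lambda|=1$. Step 3 starts from the interval $[1/n,\,2\cost(V)+1]$. It keeps more than $k$ clusters at the left endpoint and at most $k$ at the right endpoint, and so needs no monotonicity. It ends after polynomially many calls.

Applying~\eqref{eq:lmp} at $\lambda_1$ gives $\cost(\cQ)\le188\cdot\OPT$ and $\lambda_1\le2\,\OPT/t$. Since $(\lambda_2-\lambda_1)s\le1\le\OPT$, applying it at $\lambda_2$ gives
\[ \cost(\cP)\le94\,(3+2s/t)\cdot\OPT. \]
Thus a clustering returned in Step 4 costs at most $94\cdot47\cdot\OPT=4418\cdot\OPT$.

In Step 5, let $\eta=22t/s<1$. Every call has $\Delta>s$, so it multiplies $\cost(\cP)+\cost(\cQ)$ by at most $1+22/s$. The $t$ calls together multiply it by at most $e^\eta\le1+2\eta$. The output has exactly $k$ clusters. In terms of the clusterings from Step 3, its cost is at most
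\[ (1+2\eta)\cost(\cQ)+2\eta\cost(\cP)\le\bigl(564+188\,(3\eta+44)\bigr)\cdot\OPT\le9400\cdot\OPT. \]
This proves the theorem. \qed

\section{Reading Few Entries}\label{sec:sampling}

We derive Theorem~\ref{thm:ub} from the following one-sided approximation of the metric.

\begin{theorem}\label{thm:sampling}
There is a randomized polynomial-time algorithm that reads at most $256nk$ entries of $d$ and outputs an integer-valued metric $d'\ge d$ on $V$. With probability at least $0.99$, the optimal cost of $k$-clustering under $d'$ is at most $213\cdot\OPT$.
\end{theorem}

\paragraph{The construction.}
Let $U_0=V$. For $r=0,1,\ldots$, as long as $n_r=|U_r|$ is positive:
\begin{enumerate}
\item Draw $64k(r+1)$ pivots from $U_r$, uniformly and independently, and read their distances to all of $U_r$.
\item Remove the $\lceil n_r/2\rceil$ points of $U_r$ that are nearest to the set of pivots drawn in rounds $0,\ldots,r$. The remaining points form $U_{r+1}$.
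\item For each removed point $x$, let $z(x)$ be its nearest pivot so far, and let $\delta_x=d(x,z(x))$. Let $\rho_r$ be the largest $\delta_x$ among the points removed in this round.
\end{enumerate}
The sizes $n_r=\lfloor n/2^r\rfloor$ are not random, and at most $\sum_r64k(r+1)n/2^r\le256nk$ entries are read. Since the sets $U_r$ are nested, these entries include all those needed in Step 2, and all distances between pivots. For $x\ne y$, set
\[ d'(x,y)=\delta_x+d(z(x),z(y))+\delta_y. \]
This is a metric, and $d(x,y)\le d'(x,y)\le d(x,y)+2\delta_x+2\delta_y$.

\paragraph{Bounding the radii.}
Fix an optimal clustering for $d$, and let $C(x)$ be its cluster containing $x$. Let $u_x=d(x,c_{C(x)})$ and $v_x=|C(x)|\,u_x$. By Claim~\ref{clm:pivot}(b), $\sum_xv_x\le2\,\OPT$. Let $\theta_r$ be the $\lceil n_r/8\rceil$-th largest of the $n$ values $v_x$. For $a\ge0$ let $N(a)=|\{x:v_x>a\}|$. Then $\theta_r>a$ exactly when $n_r\le8N(a)$. As $n_{r+1}\le n_r/2$, we get
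\begin{equation}\label{eq:theta}
\sum_rn_r\theta_r=\int_0^\infty\sum_{r:\,\theta_r>a}n_r\,\mathrm{d}a\le16\int_0^\infty N(a)\,\mathrm{d}a\le32\,\OPT.
\end{equation}

\begin{lemma}\label{lmm:radii}
With probability at least $0.998$, every round satisfies $\rho_r\le16k\theta_r/n_r$.
\end{lemma}
\begin{proof}
Condition on $U_r$. Call $x\in U_r$ \emph{light} if $v_x\le\theta_r$. Call an optimal cluster \emph{large} if it contains at least $n_r/(8k)$ light points. At most $n_r/8$ points of $U_r$ are not light, and at most $n_r/8$ light points lie outside large clusters. So at least $3n_r/4$ points are light and lie in large clusters. Each of them has $u_x\le8k\theta_r/n_r$.

Say that a large cluster is \emph{missed} if none of its light points is drawn in round $r$. This has probability at most $e^{-8(r+1)}$. By Markov's inequality, the missed clusters contain at most $n_r/4$ light points, except with probability $4e^{-8(r+1)}$. In that case at least $n_r/2$ points of $U_r$ are within distance $16k\theta_r/n_r$ of a pivot, which gives the bound on $\rho_r$. The failure probabilities sum to less than $0.002$.
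\end{proof}

\paragraph{Proof of Theorem~\ref{thm:sampling}.}
For an optimal cluster $C$, let $\bar u_C$ be the average of $u_x$ over $C$, and let $I_C=\{y\in C:u_y\le2\bar u_C\}$. Then $|I_C|\ge|C|/2$. Let $\chi_{C,r}$ be the indicator of the event that $I_C\subseteq U_r$ and no point of $I_C$ is drawn in round $r$. We have $\E\chi_{C,r}\le\exp(-32k|C|/n_r)$.

We claim that every $x\in C$ satisfies
\begin{equation}\label{eq:delta}
\delta_x\le u_x+2\bar u_C+\sum_r\chi_{C,r}\,\rho_r.
\end{equation}
Let $r^*$ be the first round in which a point of $I_C$ is drawn or removed. If $x$ is removed in a round $r<r^*$, then $\chi_{C,r}=1$ and $\delta_x\le\rho_r$. Otherwise, $\delta_x$ is at most the distance from $x$ to the pivots of rounds $0,\ldots,r^*$. If some $y\in I_C$ is drawn in round $r^*$, this distance is at most $d(x,y)\le u_x+2\bar u_C$. If not, then $\chi_{C,r^*}=1$ and some $y\in I_C$ is removed in round $r^*$, so the distance is at most $d(x,y)+\rho_{r^*}$. This proves~\eqref{eq:delta}.

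Multiply~\eqref{eq:delta} by $|C|$ and sum over all points. On the event of Lemma~\ref{lmm:radii},
\[ \sum_x|C(x)|\,\delta_x\le3\sum_xv_x+W,\qquad\text{where}\quad W=\sum_r\frac{16k\theta_r}{n_r}\sum_C\chi_{C,r}|C|^2. \]
There are at most $k$ clusters, and $m^2e^{-am}\le a^{-2}$ for all $a,m>0$. Together with~\eqref{eq:theta}, this gives
\[ \E W\le\sum_r\frac{16k\theta_r}{n_r}\cdot k\cdot\Bigl(\frac{n_r}{32k}\Bigr)^2=\frac1{64}\sum_rn_r\theta_r\le\frac{\OPT}{2}. \]
So $W\le100\cdot\OPT$ with probability at least $0.995$. Both events hold with probability at least $0.99$, and then $\sum_x|C(x)|\delta_x\le106\cdot\OPT$. Under $d'$, the fixed clustering costs at most $\OPT+2\sum_x|C(x)|\delta_x\le213\cdot\OPT$. \qed

\paragraph{Proof of Theorem~\ref{thm:ub}.}
Run Algorithm~\ref{alg:main} on $d'$, which requires no further entries of $d$. Since $d\le d'$, the output costs no more under $d$ than under $d'$. With probability at least $0.99$, the latter cost is at most $9400\cdot213\cdot\OPT$. \qed

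\section{Lower Bound}

In this section we prove Theorem~\ref{thm:lb}.

\paragraph{The distribution.}
Give $k$ fixed points the labels $1,\ldots,k$, and give each of the other $n-k$ points an independent uniform label. Distinct points are at distance $1$ if their labels agree, and at distance $K$ otherwise, where $K>\gamma n^2$ is an integer. This is a metric. The partition by labels costs less than $n^2$. Every other clustering with at most $k$ clusters puts two different labels together, and costs at least $K$. So a $\gamma$-approximation must be the partition by labels.

\paragraph{Counting queries.}
Let $b=\lfloor k/2\rfloor$, and let $x$ be a point with a random label. Fix the random bits of the algorithm and all the other labels. Simulate the algorithm, answering $K$ to each query that involves $x$, until it halts or asks its $b$-th such query. The answers given rule out at most $b-1$ labels for $x$.

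For each remaining label, the actual run agrees with the simulation. Hence either all of these runs ask $b$ queries involving $x$, or they all halt with the same output, which is correct for at most one label. It follows that at most $b$ of the $k$ labels lead to a correct run with fewer than $b$ queries involving $x$.

The algorithm is correct with probability at least $2/3$. So with probability at least $2/3-b/k\ge1/6$, it asks at least $b$ queries involving $x$. A query involves two points, so the expected number of queries is at least $(n-k)b/12\ge nk/72$. This proves Theorem~\ref{thm:lb}. \qed

\appendix

\section{Squared Distances}\label{app:relaxed}

Let $d$ be symmetric, nonnegative, integer-valued and zero on the diagonal. Call it \emph{$\tau$-relaxed}, for $\tau\ge1$, if $d(x,z)\le\tau\,(d(x,y)+d(y,z))$ for all $x,y,z$. The square of a metric is $2$-relaxed.

\begin{theorem}
For every fixed $\tau$, Theorems~\ref{thm:main} and~\ref{thm:ub} hold for $\tau$-relaxed inputs, with approximation ratios that depend only on $\tau$.
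\end{theorem}
\begin{proof}
We go through the uses of the triangle inequality. Each involves a path of at most three steps, and so loses a factor of at most $\tau^2$. Being at distance zero is still an equivalence relation, and the second part of Claim~\ref{clm:pivot}(b) is unchanged.

\emph{Theorem~\ref{thm:price}.} Inequality~\eqref{eq:weak} and Lemma~\ref{lmm:mass} do not use the triangle inequality. In Lemma~\ref{lmm:tight} only the last bound changes, to $D(y,S_i)\le\tau\alpha_y$. In the definition of ``near'', replace $3t_i$ by $3\tau t_i$. Lemma~\ref{lmm:witness} then holds with $2\tau^2$ in place of $2$. Indeed, if $m_\ell\le m_j/(2\tau^2)$, then
\[ m_\ell\,d(x,c_\ell)\le\tau^2m_\ell\bigl(d(x,c_j)+d(c_j,y)\bigr)+\tau m_\ell\,d(y,c_\ell)\le\tfrac12(3\tau+1)t_i+\tau t_i\le3\tau t_i. \]
Hence~\eqref{eq:guest} and Lemma~\ref{lmm:guests} hold up to factors that depend only on $\tau$. This gives Theorem~\ref{thm:price} with $94$ replaced by some $C_1(\tau)$.

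\emph{Theorem~\ref{thm:remove}.} The construction and the count of roots are unchanged. The upper bounds in Lemmas~\ref{lmm:pivots} and~\ref{lmm:teams} are multiplied by fixed powers of $\tau$. So $22$ is replaced by some $C_2(\tau)$. With the test $s\le C_2(\tau)\,t$ in Step 4, the proof of Theorem~\ref{thm:main} gives the ratio $O(C_1(\tau)C_2(\tau))$.

\emph{Theorem~\ref{thm:ub}.} The function $d'$ is $\tau$-relaxed, and satisfies $d\le\tau^2d'$ and $d'(x,y)\le2\tau^2(d(x,y)+\delta_x+\delta_y)$. The bound of Lemma~\ref{lmm:radii} loses a factor of $\tau$, and~\eqref{eq:delta} loses a factor of $\tau^2$. All probability estimates are unchanged.
\end{proof}

\end{document}
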